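\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question1}{Question 1}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{cor1}{Corollary 1}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Pcal}{\mathcal{P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lcm}{lcm}

\title{The second eigenvalue of congruence quotients of Kac--Moody buildings}
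\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal form of the Ramanujan bound for Kac--Moody groups of rank two over $\FF_q$. If the Cartan matrix has off-diagonal entries $-a,-b$, the nontrivial spectrum of every congruence quotient of the tree lies in $[-\sqrt{abq},\sqrt{abq}]$. For every Cartan matrix, the endpoints are attained for infinitely many $q$, so the classical bound $2\sqrt q$ fails in every hyperbolic type. We deduce an analog of Selberg's theorem for Kac--Moody groups of arbitrary type over large finite fields. The proof applies the Hodge index theorem to a Deligne--Lusztig surface.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a congruence subgroup of $SL_2(\FF_q[t])$. It acts on the $(q+1)$-regular Bruhat--Tits tree with a quotient of finite volume. Drinfeld's proof of the Petersson conjecture (\cite{Dr}) implies that the spectrum of the adjacency operator on this quotient lies in $[-2\sqrt q,2\sqrt q]$, apart from the trivial eigenvalues $\pm(q+1)$ (see \cite{Mo}). This is the function field case of Selberg's eigenvalue conjecture. The congruence structure matters here, since a general tree lattice need not have any spectral gap (\cite{BL}).

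The same situation arises for any Kac--Moody group $\Lambda$ over $\FF_q$ with Cartan matrix
\begin{equation}\label{cartan}\tag{1}
\begin{pmatrix}2&-a\\-b&2\end{pmatrix},
\end{equation}
where $ab\geq4$. The group $\Lambda$ acts on a $(q+1)$-regular tree, and its positive unipotent subgroup $U$ is a non-uniform tree lattice (\cite{CG}, \cite{Re}). The height of roots defines principal congruence subgroups $\Gamma_n\subset U$ (\S\ref{sec-cong}). A \emph{congruence subgroup} is a subgroup $\Gamma\subset\Lambda$ which contains some $\Gamma_n$ with finite index. Write $\lambda(\Gamma)$ for the norm of the adjacency operator on the square-integrable functions on the quotient which are orthogonal to the two trivial eigenfunctions.

\begin{question1}
Is $\lambda(\Gamma)$ bounded away from $q+1$ as $\Gamma$ runs through the congruence subgroups? Does one have $\lambda(\Gamma)\leq2\sqrt q$? If not, what is the correct bound?
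\end{question1}

The case $a=b=2$ includes the congruence subgroups of $SL_2(\FF_q[t])$ of level a power of $t$. In the hyperbolic case $ab>4$, no Langlands correspondence is available. Ali, Carbone and Garrett (\cite{ACG}) studied Eisenstein series for $a=b$ at level one, where the quotient is a ray. They conjecture that there are no exceptional eigenvalues at that level, and they raise the problems of describing the spectrum and of finding cusp forms at higher level. We know of no nontrivial bound in the literature which is uniform in the level when $ab>4$. Our main result is the following.

\begin{thm1}[Th.~\ref{thm-main}]
For every $q$ and every congruence subgroup $\Gamma$, one has $\lambda(\Gamma)\leq\sqrt{abq}$.
\end{thm1}

This is a uniform spectral gap as soon as $q\geq ab-2$. For $a=b=2$ it recovers Drinfeld's bound at these levels, without automorphic representations. The constant cannot be lowered:

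\begin{thm2}[Th.~\ref{thm-sharp}]
Let $n=a+b+1$.
\begin{enumerate}
\item For every $q$, one has $\lambda(\Gamma_n)\geq\sqrt{dq}$, where $d=\min(a,q-1)$.
\item Assume either that $b=1$ and $q>a$, or that $q=r^2$ and $\lcm(a,b)$ is a proper divisor of $r+1$. Then $\lambda(\Gamma_n)=\sqrt{abq}$, and this number is the eigenvalue of a finitely supported eigenfunction on the quotient.
\end{enumerate}
\end{thm2}

For example, when $a=b=3$ and $q=25$ we find the eigenvalue $15$, whereas $2\sqrt q=10$. These examples have higher level, so they do not contradict the conjecture of \cite{ACG}. Since there are infinitely many primes $r\equiv-1$ modulo $\lcm(a,b)$, we obtain:

\begin{cor1}
For each matrix \eqref{cartan}, the smallest constant $C$ such that $\lambda(\Gamma)\leq C\sqrt q$ for all $q$ and all congruence subgroups $\Gamma$ is $C=\sqrt{ab}$. In particular, the Ramanujan bound holds for all $q$ and $\Gamma$ if and only if the matrix is of affine type.
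\end{cor1}

We do not determine $\sup_\Gamma\lambda(\Gamma)$ for each individual $q$, and Theorem 1 gives no information when $q<ab-2$.

Now let $A=(a_{ij})_{i,j\in I}$ be an arbitrary generalized Cartan matrix. Denote by $\rho$ the largest eigenvalue of the symmetric matrix with zero diagonal and off-diagonal entries $\sqrt{a_{ij}a_{ji}}$. For functions on the chambers of the building, let $P_i$ be the average over panels of type $i$, and put $\Delta=\sum_i(1-P_i)$. Let $Q_n\subset U/\Gamma_n$ be the subgroup generated by the simple root groups. It is all of $U/\Gamma_n$ if the characteristic exceeds $|a_{ij}|$ for all $i\neq j$ (\cite[6.11]{Ro}, \cite{CR}).

\begin{thm3}[Th.~\ref{thm-rank}]
The following assertions hold.
\begin{enumerate}
\item Assume $q+1>\rho\sqrt q$. On every congruence quotient of the building, the nonzero spectrum of $\Delta$ is bounded below by $1-\rho\sqrt q/(q+1)$.
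\item Assume $q>\rho^2$. For $n\geq2$, the nonzero Laplace eigenvalues of the Cayley graph of $Q_n$ with respect to the simple root groups are at least $q-\rho\sqrt q$.
\end{enumerate}
\end{thm3}

When $a_{ij}a_{ji}\leq3$ for all $i\neq j$, gaps of this kind follow for large $q$ from property (T), by the work of Dymara--Januszkiewicz (\cite{DJ}) and Ershov--Jaikin-Zapirain (\cite{EJ}). For the other matrices property (T) fails. Theorem 3 gives property $(\tau)$ for the congruence quotients with no restriction on the matrix. We deduce it from Theorem 1 by the method of angles between subspaces (\cite{DJ}, \cite{EJ}, \cite{Kas}). Theorem 1 takes the place of the Feit--Higman eigenvalues $\sqrt q,\sqrt{2q},\sqrt{3q}$ of finite generalized polygons, which are the values of $\sqrt{abq}$ for $ab=1,2,3$.

Let us describe the proof of Theorem 1. We realize the tree as the dual graph of a configuration of projective lines on a surface of infinite level. The surface is obtained by pulling back the Lang map of a pro-unipotent group to a plane. The two types of lines have self-intersections $-aq$ and $-b$. At finite level, the intersection form is therefore the adjacency form minus $\sqrt{abq}$, up to rescaling, and the Hodge index theorem gives the bound.

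For finite groups of Lie type, this description of the Deligne--Lusztig variety (\cite{DL}) of a Coxeter element is due to Lusztig (\cite{Lu}). The ambient space is a version of Kashiwara's thick flag scheme (\cite{Kash}). Bounding eigenvalues by the Hodge index theorem goes back to the proof of the Riemann hypothesis for curves. Hecke operators also appear as intersection matrices of supersingular cycles on Hilbert modular varieties (\cite{TX}).

\section{Congruence subgroups of Kac--Moody groups}

\subsection{Notation}\label{sec-not}
We fix an algebraic closure $k$ of $\FF_q$. Schemes are over $k$, and $F$ denotes the $q$-Frobenius of those defined over $\FF_q$. The facts recalled in \S\ref{sec-not} and \S\ref{sec-cong} can be found in \cite{Ti}, \cite[\S\S1--3, \S6]{Ro} and \cite[Ch.~7--8]{Ma}.

\subsubsection{The group and its building}
Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Let $\mathfrak g$ be its Kac--Moody algebra over $\QQ$. The positive part $\mathfrak n$ has generators $e_i$ and defining relations $(\ad e_i)^{1-a_{ij}}e_j=0$ for $i\neq j$. Let $W$ be the Weyl group, with simple reflections $s_i$ and length function $\ell$.

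For a field $K$, let $G(K)$ be the simply connected minimal Kac--Moody group. It is generated by the subgroups $SL_2(K)$ attached to the simple roots. We write $x_i(c)$ and $\dot s_i$ for the elements $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the $i$-th copy of $SL_2$, and $U_i$ for the root group formed by the $x_i(c)$. For $w\in W$, let $\dot w$ be the product of the $\dot s_i$ along a reduced word. Let $U(K)$ be the subgroup generated by the positive real root groups, and $B^-(K)$ the negative Borel subgroup.

The set $X(K)=G(K)/B^-(K)$ is the set of chambers of a building. Denote its base chamber by $o$. The Birkhoff decomposition reads
\begin{equation}\label{birkhoff}
X(K)=\bigsqcup_{w\in W}U(K)\,\dot wo.
\end{equation}
The stabilizer of $\dot wo$ in $U(K)$ is the group $U_w(K)$ generated by the root groups of the $\ell(w)$ roots $\alpha>0$ with $w^{-1}\alpha<0$. The group $U_w(\FF_q)$ has order $q^{\ell(w)}$. We put
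\[
\Lambda=G(\FF_q),\qquad U=U(\FF_q),\qquad X=X(\FF_q).
\]
By uniqueness of the coordinates on Bruhat cells, $X$ is the set of $F$-fixed points of $X(k)$.

\subsubsection{The pro-unipotent group}
Let $\Acal=\bigoplus_{m\geq0}\Acal_m$ be the subring of the enveloping algebra of $\mathfrak n$ generated by the $e_i^m/m!$, graded by height. It is a Hopf algebra over $\ZZ$. Let $\UU$ be the spectrum of the graded dual of $\Acal\otimes k$. Its points over a $k$-algebra $R$ are the group-like elements of $\prod_m\Acal_m\otimes R$. It is defined over $\FF_q$, and $U(k)$ is a subgroup of $\UU(k)$, with $x_i(c)=\sum_mc^me_i^m/m!$.

Let $\UU_n$ be the normal subgroup of elements congruent to $1$ modulo heights $\geq n$. Then $\UU=\varprojlim\UU/\UU_n$, and the groups $\UU_m/\UU_n$ for $m\leq n$ are smooth, connected and unipotent. The coefficient of $e_i$ is a homomorphism $c_i:\UU\to\mathbf G_a$. Its kernel $\UU^{(i)}$ satisfies $\UU=\UU^{(i)}\rtimes U_i$. The $i$-th copy of $SL_2$ acts on $\UU^{(i)}$ by the adjoint action, so $\UU$ is a subgroup of the affine group scheme
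\begin{equation}\label{parab}
\UU^{(i)}\rtimes SL_2.
\end{equation}
In this group, the lower unipotent subgroup of $SL_2$ commutes with $U_j$ for $j\neq i$.

\subsection{Congruence subgroups}\label{sec-cong}

\begin{definition}
The principal congruence subgroup of level $n$ is $\Gamma_n=U\cap\UU_n(k)$. A congruence subgroup is a subgroup of $\Lambda$ which contains some $\Gamma_n$ with finite index.
\end{definition}

The $\Gamma_n$ are normal of finite index in $U$. They form a basis of neighborhoods of $1$ for the group topology induced on $\Lambda$ by the Mathieu--Rousseau completion. In particular, every conjugate of $\Gamma_n$ in $\Lambda$ contains some $\Gamma_m$. It follows that the pointwise stabilizer of a nonempty finite set of chambers of the opposite building is a congruence subgroup.

Let a group $\Gamma$ act on a set $V$ with finite stabilizers $\Gamma_v$. We write $L^2(\Gamma\backslash V)$ for the space of invariant functions such that
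\[
\|f\|^2=\sum_{v\in\Gamma\backslash V}\frac{|f(v)|^2}{|\Gamma_v|}<\infty.
\]
Replacing $\Gamma$ by a subgroup multiplies this sum by the index. We call $f$ finitely supported if its support is a finite union of orbits.

\subsection{The case of rank two}\label{sec-rk2}
Until the end of \S\ref{sec-opt}, we take $I=\{1,2\}$, $a_{12}=-a$ and $a_{21}=-b$, with $a,b\geq1$. We put
\[
\theta=\sqrt{abq}.
\]
Let $V$ be the set of panels of $X$. It is the vertex set of a $(q+1)$-regular bipartite graph with edge set $X$. This graph is a tree if $ab\geq4$, but the arguments also apply when $ab\leq3$. Let $v_i$ be the vertex of type $i$ of the edge $o$. The edges at $v_i$ are $\dot s_io$ and the $x_i(c)o$ for $c\in\FF_q$.

For a congruence subgroup $\Gamma$, the adjacency operator $Tf(v)=\sum_{v'\sim v}f(v')$ is self-adjoint on $L^2(\Gamma\backslash V)$, of norm at most $q+1$. By \eqref{birkhoff} and the convergence of $\sum_wq^{-\ell(w)}$, this space contains the constant function $\mathbf 1$ and the function $\varepsilon$ equal to $(-1)^i$ on vertices of type $i$. Their eigenvalues are $q+1$ and $-(q+1)$. We define $\lambda(\Gamma)$ as the norm of $T$ on $\{\mathbf 1,\varepsilon\}^\perp$. Multiplication by $\varepsilon$ anticommutes with $T$, so $\lambda(\Gamma)$ is also the largest point of the spectrum of $T$ on this subspace.

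\section{The thick flag scheme}

We need a separated scheme which contains $\UU$ as an open subset and carries an action of $G(k)$. The following version of Kashiwara's construction is sufficient.

\subsection{Construction}
Let $\delta$ be a weight with $\langle\delta,\alpha_i^\vee\rangle=1$ for $i=1,2$. For $d\geq0$, let $M_d$ be the irreducible $\mathfrak g$-module with a lowest weight vector $m_d$ of weight $-d\delta$. Since $A$ is symmetrizable, \cite[Cor.~10.4]{Kac} gives two facts. The annihilator of $m_d$ in the enveloping algebra of $\mathfrak n$ is the left ideal generated by the $e_i^{d+1}$. Moreover, there is a map of $\mathfrak g$-modules
\begin{equation}\label{cartanprod}
M_{d+d'}\to M_d\otimes M_{d'},\qquad m_{d+d'}\mapsto m_d\otimes m_{d'}.
\end{equation}

Let $R_d$ be the graded dual of $(\Acal m_d)\otimes k$. The surjection $\Acal\to\Acal m_d$ is bijective in heights $\leq d$. By duality, the map $\phi\mapsto(u\mapsto\phi(um_d))$ embeds $R_d$ in $k[\UU]$, and $k[\UU]$ is the union of the $R_d$. The maps \eqref{cartanprod} are compatible with the coproduct of $\Acal$. Hence $R=\bigoplus_dR_d\zeta^d$ is a graded subring of $k[\UU][\zeta]$. Define
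\[
\Pcal=\Proj R.
\]
This is a separated scheme defined over $\FF_q$, and its open subset $\{\zeta\neq0\}$ is $\Spec k[\UU]=\UU$.

The module $R_d$ is integrable and its weights are bounded above. It therefore carries actions of $G(k)$ and of the group schemes \eqref{parab}, which agree on their common root groups (\cite[\S3]{Ro}). By equivariance of \eqref{cartanprod}, these groups act on the ring $R$, and so on $\Pcal$. The group $\UU$ acts on the open subset $\UU\subset\Pcal$ by left translation.

\subsection{The building inside $\Pcal$}
The point $1\in\UU\subset\Pcal$ is given by the vectors $m_d$, so it is fixed by $B^-(k)$. It is not fixed by $\dot s_i$, which changes the weight of $m_1$. Its stabilizer in $G(k)$ is a standard parabolic subgroup, and must therefore be $B^-(k)$. We thus identify $X(k)$ with the orbit of $o=1$ in $\Pcal(k)$. This identification commutes with $F$.

\begin{lemma}\label{lem-thin}
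Let $h\in\UU(\FF_q)$. If $h$ maps some point of $X(k)$ into $X(k)$, then $h\in U$.
\end{lemma}

\begin{proof}
We first show by induction on $\ell(w)$ that an element $g\in\UU(k)$ fixing $\dot wo$ lies in $U_w(k)$. This is clear for $w=1$. Otherwise, write $w=s_iw_1$ with $\ell(w_1)<\ell(w)$, and $g=g'x_i(c)$ with $g'\in\UU^{(i)}(k)$. Since $w^{-1}\alpha_i<0$, the element $x_i(c)$ lies in $U_w(k)$. Hence $g'$ fixes $\dot wo$, and $\dot s_i^{-1}g'\dot s_i\in\UU(k)$ fixes $\dot w_1o$. By induction, $g'\in\dot s_iU_{w_1}(k)\dot s_i^{-1}\subset U_w(k)$.

Now let $h$ be as in the statement. By \eqref{birkhoff}, there are $u,u'\in U(k)$ and $w,w'\in W$ such that $g=u'^{-1}hu$ maps $\dot wo$ to $\dot w'o$. The vector $g\dot wm_1$ is the sum of $\dot wm_1$ and terms of higher weight. Hence $w\delta=w'\delta$, so $w=w'$. The first part of the proof gives $h\in U(k)$. Then $ho$ is an $F$-fixed chamber in $U(k)o$, so it equals $u''o$ for some $u''\in U$, by \eqref{birkhoff}. It follows that $h=u''$.
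\end{proof}

Consider the orbit map $\PP^1\to\Pcal$ of $o$ under the $i$-th copy of $SL_2$. The preimage of $\UU$ is $\Aff^1$, and it maps isomorphically onto the closed subgroup $U_i$. By equivariance and properness, the orbit map is a closed immersion. Denote its image by $C_i$. For a vertex $v=gv_i$ with $g\in\Lambda$, put $C_v=gC_i$. Then $C_v(k)$ is a panel of the building $X(k)$, and its $F$-fixed points are the edges at $v$. In particular, $C_v$ depends only on $v$.

\begin{lemma}\label{lem-dual}
Let $v\neq v'$ be vertices. If they are adjacent, then $C_v$ and $C_{v'}$ meet exactly at the edge joining them. Otherwise, these curves are disjoint.
\end{lemma}

\begin{proof}
Two distinct panels of $X(k)$ share at most one chamber. Both of our panels are stable under $F$, so a common chamber lies in $X$.
\end{proof}

\section{The Deligne--Lusztig surface}

\subsection{The Lang torsor}
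The map $(s,t)\mapsto x_1(s)x_2(t)$ is a section of $(c_1,c_2)$. It is thus a closed immersion of $\Aff^2$ into $\UU$, and into $\UU/\UU_n$ for $n\geq2$. Let $\widetilde Y\subset\UU$ be the preimage of this plane under the Lang map. It carries functions $s,t$ characterized by
\begin{equation}\label{lang}
u^{-1}F(u)=x_1(s)x_2(t).
\end{equation}
Explicitly, $s=c_1^q-c_1$ and $t=c_2^q-c_2$. Define $\widetilde Y_n\subset\UU/\UU_n$ in the same way. By Lang's theorem, $(s,t):\widetilde Y_n\to\Aff^2$ is a finite \'etale torsor under $\UU(\FF_q)/\UU_n(\FF_q)$, acting by left translation.

Let $Y_n$ be the connected component of $1$ in $\widetilde Y_n$. Then $Y=\varprojlim Y_n$ is the connected component of $o$ in $\widetilde Y$. It is an integral closed subscheme of $\UU$. It is a pro-\'etale Galois cover of $\Aff^2$, whose group is the closed subgroup
\[
H=\{h\in\UU(\FF_q)\mid hY=Y\}.
\]
For an open subgroup $H'\subset H$, the quotient $Y/H'$ is an irreducible surface, finite \'etale over $\Aff^2$. We put $H_n=H\cap\UU_n(k)$.

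The lines $U_1$ and $U_2$ lie in $\widetilde Y$ and pass through $o$. Hence they lie in $Y$, and $U_i(\FF_q)\subset H$. We have $t=0$ on $U_1$ and $s=0$ on $U_2$. Let $Z$ be the closure of $Y$ in $\Pcal$, with its reduced structure. It is integral and separated, it contains $C_1$ and $C_2$, and $Z\cap\UU=Y$.

\subsection{The action of $\Lambda$}
The behavior of $s,t$ at infinity is governed by the Gauss decomposition in $SL_2$. A similar device is used in \cite[\S\S3.2--3.3]{Kos} to compute boundary valuations for Frobenius-twisted conjugation.

\begin{lemma}\label{lem-trans}
Let $u$ be a point of $\widetilde Y$ with values in a $k$-algebra, such that $c=c_i(u)$ is invertible. Then the point $\dot s_i\cdot u$ of $\Pcal$ lies in $\widetilde Y$. Its coordinates $(\tilde s,\tilde t)$ are
\[
\begin{cases}
\left(c^{-1}-c^{-q},\ (-c^q)^a\,t\right)&\text{if }i=1,\\
\left((-c)^b\,s,\ c^{-1}-c^{-q}\right)&\text{if }i=2.
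\end{cases}
\]
\end{lemma}

\begin{proof}
In the $i$-th copy of $SL_2$, we have
\begin{equation}\label{gauss}
\dot s_ix_i(c)=x_i(-c^{-1})\beta(c),\qquad\beta(c)=\begin{pmatrix}-c^{-1}&0\\-1&-c\end{pmatrix}.
\end{equation}
Write $u=u'x_i(c)$ with $u'\in\UU^{(i)}$. In the group \eqref{parab}, the element
\[
\tilde u=\dot s_iu\beta(c)^{-1}=(\dot s_iu'\dot s_i^{-1})\,x_i(-c^{-1})
\]
belongs to $\UU$. Since $\beta(c)$ fixes $o$, it is the point $\dot s_i\cdot u$. As $F(\dot s_i)=\dot s_i$, equation \eqref{lang} gives
\[
\tilde u^{-1}F(\tilde u)=\beta(c)\,x_1(s)x_2(t)\,\beta(c^q)^{-1}.
\]
We now use the two identities
\[
\beta(c)x_i(c^q-c)\beta(c^q)^{-1}=x_i(c^{-1}-c^{-q}),\qquad
\beta(c)x_j(y)\beta(c)^{-1}=x_j\left((-c)^{-a_{ij}}y\right)\quad(j\neq i).
\]
The first follows from \eqref{gauss}. The second holds because $\beta(c)$ is the product of $\alpha_i^\vee(-c^{-1})$ and a lower unipotent matrix. If $i=1$, then $s=c^q-c$, and we insert $\beta(c^q)^{-1}\beta(c^q)$ between $x_1(s)$ and $x_2(t)$. If $i=2$, then $t=c^q-c$, and we insert $\beta(c)^{-1}\beta(c)$. This yields the formulas.
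\end{proof}

\begin{proposition}\label{prop-action}
The following assertions hold.
\begin{enumerate}
\item The group $\Lambda$ preserves $Z$. In particular, $U\subset H$ and $U\cap H_n=\Gamma_n$.
\item Let $g\in\Lambda$. For all large $n$, the subgroup $g^{-1}H_ng$ of $\Aut(\Pcal)$ is an open subgroup of $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Lambda$ is generated by the $\dot s_i$ and the subgroups $U_i(\FF_q)$ of $H$. For (1), it is thus enough to treat $\dot s_i$. The set $\dot s_iZ\cap\UU$ contains $o$, because $\dot s_iC_i=C_i$. It is irreducible. Its generic point lies in $\widetilde Y$ by Lemma \ref{lem-trans}, since $c_i$ is nonzero on $Y$. It is therefore contained in the connected component $Y$ of the closed set $\widetilde Y$. Hence $\dot s_iZ\subset Z$, and equality holds because $\dot s_i$ has finite order.

For (2), consider the elements $g\in\Lambda$ such that conjugation by $g$ restricts to a homeomorphism between two open subgroups of $H$. They form a subgroup containing $U$. Conjugation by $\dot s_i$ is an automorphism of the profinite group $\UU^{(i)}(\FF_q)$. By (1), it preserves the stabilizer of $Z$ in this group, which is the open subgroup $H\cap\UU^{(i)}(k)$ of $H$. Our subgroup is therefore all of $\Lambda$.
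\end{proof}

\subsection{Surfaces of finite level}
For $N\geq1$, let $V_N$ be the set of vertices all of whose edges lie in $\bigcup_{\ell(w)\leq N}U\dot wo$. These sets are $U$-stable and exhaust $V$. Put $\kappa_v=aq$ if $v$ has type $1$, and $\kappa_v=b$ if $v$ has type $2$.

\begin{proposition}\label{prop-surface}
Fix $N$. For all large $n$, the group $\Gamma_n$ acts freely on $V_N$, and there is a smooth irreducible projective surface containing curves $D_v\simeq\PP^1$, indexed by $\Gamma_n\backslash V_N$, such that
\begin{align}
D_v^2&=-\kappa_v,\label{selfint}\\
D_v\cdot D_{v'}&=\#\{v''\in\Gamma_nv'\mid v''\sim v\}\qquad\text{if }v'\notin\Gamma_nv.\label{crossint}
\end{align}
\end{proposition}

\begin{proof}
By Prop.~\ref{prop-action}, we may assume that $\dot w^{-1}H_n\dot w$ is an open subgroup of $H$ whenever $\ell(w)\leq N$. Consider the open subset
\[
Z_N=\bigcup_{u\in U,\ \ell(w)\leq N}u\dot wY\ \subset\ Z.
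\]
Since $U$ normalizes $H_n$, each chart $u\dot wY$ is stable under $H_n$, which acts on it as $\dot w^{-1}H_n\dot w$ acts on $Y$. There are only finitely many distinct charts, because $\Gamma_n\subset H_n$ has finite index in $U$. The quotients of the charts glue to a smooth irreducible surface $S$ of finite type, and we obtain a pro-\'etale $H_n$-torsor
\[
\pi:Z_N\to S.
\]
The map $\pi$ is integral and surjective. The diagonal of $S$ is the image of the diagonal of $Z_N$ under the closed map $\pi\times\pi$, so $S$ is separated. By Nagata's theorem and resolution of surface singularities, $S$ is an open subset of a smooth projective surface. The intersection numbers of complete curves contained in $S$ can be computed in $S$.

A vertex $v\in V_N$ can be written $u\dot wv_i$ with $u\in U$ and $\ell(w)<\ell(ws_i)\leq N$. Then $C_v\subset u\dot wY\cup u\dot w\dot s_iY\subset Z_N$. We put $D_v=\pi(C_v)$. The stabilizer of $v$ in $\Gamma_n$ fixes $u\dot w\dot s_io$, which is the only edge at $v$ in $U\dot w\dot s_io$. As $H_n$ acts freely on $Z_N(k)$, this stabilizer is trivial.

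Let $v,v'\in V_N$ and $h\in H_n$, and suppose that $hC_{v'}$ meets $C_v$. Lemma \ref{lem-thin} gives $h\in\Gamma_n$. Lemma \ref{lem-dual} then shows that $hv'$ is equal or adjacent to $v$. Taking $v'=v$, we see that $\pi$ is injective on $C_v(k)$. It is also unramified, so $C_v\to D_v$ is an isomorphism. For $v'\notin\Gamma_nv$, we see that the points of $D_v\cap D_{v'}$ correspond to the neighbors of $v$ in $\Gamma_nv'$. Such a point is the image of an edge $go$, where $gY$ is one of our charts. The functions $s,t$ give \'etale coordinates on the quotient of this chart, in which the two curves are locally $t=0$ and $s=0$. The intersections are thus transverse, which proves \eqref{crossint}.

It remains to compute $D_v^2$. Since $\pi^*\Omega_S=\Omega_{Z_N}$, translation by $\Lambda$ identifies the conormal bundle of $D_v$ with the kernel of $\Omega_Z|_{C_i}\to\Omega_{C_i}$, where $i$ is the type of $v$. The curve $C_i$ has coordinate $c=c_i$. The chart $Y$ contains its locus $c\neq\infty$, and the chart $\dot s_i^{-1}Y$ contains its locus $c\neq0$. For $i=1$, the kernel is generated by $dt$ on the first chart and by $d\tilde t$ on the second. Along $C_1$, Lemma \ref{lem-trans} gives
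\[
dt=\pm c^{-aq}\,d\tilde t.
\]
So $dt$ is a section whose only zero is at $c=\infty$, of order $aq$. For $i=2$, we find in the same way that $ds=\pm c^{-b}d\tilde s$ along $C_2$. Hence the conormal bundle has degree $\kappa_v$, which proves \eqref{selfint}.
\end{proof}

\subsection{The eigenvalue bound}

\begin{proposition}\label{prop-index}
Let $\Gamma$ be a congruence subgroup. The quadratic form
\[
\Phi(f)=\langle Tf,f\rangle-\theta\|f\|^2
\]
is not positive definite on any plane of real-valued functions in $L^2(\Gamma\backslash V)$.
\end{proposition}

\begin{proof}
Assume that such a plane exists. The form $\Phi$ is continuous, so we may assume that the plane consists of finitely supported functions. Their supports lie in $V_N$ for some $N$. Choose $n$ as in Prop.~\ref{prop-surface}, with $\Gamma_n\subset\Gamma$. Replacing $\Gamma$ by $\Gamma_n$ multiplies $\Phi$ by a positive constant, so we may assume $\Gamma=\Gamma_n$. To a function $f$ supported in $V_N$, attach the real divisor
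\[
D(f)=\sum_{v\in\Gamma_n\backslash V_N}\frac{f(v)}{\sqrt{\kappa_v}}\,D_v.
\]
Adjacent vertices satisfy $\kappa_v\kappa_{v'}=\theta^2$. Hence \eqref{selfint} and \eqref{crossint} give
\[
D(f)^2=-\|f\|^2+\theta^{-1}\langle Tf,f\rangle=\theta^{-1}\Phi(f).
\]
By the Hodge index theorem (\cite[V, Th.~1.9]{Har}), the intersection form of a smooth irreducible projective surface has exactly one positive direction. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm-main}
For every congruence subgroup $\Gamma$, one has $\lambda(\Gamma)\leq\sqrt{abq}$.
\end{theorem}

\begin{proof}
Assume $\lambda(\Gamma)>\theta$. Then $q+1>\theta$, so $\Phi(\mathbf 1)>0$. There is also a real function $f\perp\mathbf 1$ with $\Phi(f)>0$. Since $\mathbf 1$ is an eigenfunction of $T$, these two functions are orthogonal for $\Phi$. This contradicts Prop.~\ref{prop-index}.
\end{proof}

\section{Optimality of the bound}\label{sec-opt}

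\subsection{The coset graph}
For $n\geq2$, the groups $U_i(\FF_q)$ embed in $U/\Gamma_n$, with trivial intersection. Let $Q_n$ be the subgroup they generate. Let $\Gcal_n$ be the bipartite graph whose vertices are the cosets $gU_i(\FF_q)$ in $Q_n$, with an edge from $gU_1(\FF_q)$ to $gU_2(\FF_q)$ for each $g\in Q_n$. It is connected and $q$-regular. We compare it with the full quotient, as is done in the affine case in \cite{Us}.

\begin{lemma}\label{lem-core}
Let $\sigma$ be an eigenvalue of $\Gcal_n$ with $0<\sigma<q$. Then $\sigma\leq\lambda(\Gamma_n)\leq\theta$. If $\sigma=\theta$, then $T$ has a finitely supported eigenfunction of eigenvalue $\theta$ on $\Gamma_n\backslash V$.
\end{lemma}

\begin{proof}
The stabilizer of $v_i$ in $U$ fixes $\dot s_io$, so it is $U_i(\FF_q)$. The neighbors of $v_1$ are the $x_1(c)v_2$ and $\dot s_1v_2$. The last one has no edge in $Uo$, so it is not in $Uv_2$. The same holds with the types exchanged. Hence $\Gcal_n$ is an induced subgraph of the quotient graph, on vertices with trivial stabilizers in $\Gamma_n$.

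Extend by zero the eigenfunctions of $\Gcal_n$ for $q$ and $\sigma$. They span a plane on which $\langle Tf,f\rangle\geq\sigma\|f\|^2$. Choose a nonzero $f\perp\mathbf 1$ in this plane. On $\mathbf 1^\perp$ we have $T\leq\lambda(\Gamma_n)\leq\theta$, by Th.~\ref{thm-main}. This gives the inequalities. If $\sigma=\theta$, then $\langle(\theta-T)f,f\rangle=0$, and hence $Tf=\theta f$.
\end{proof}

\subsection{Eigenvalues attached to polynomials}
Let $\psi$ be a nontrivial additive character of $\FF_q$.

\begin{proposition}\label{prop-poly}
Let $P\in\FF_q[x,y]$ have degree $\leq a$ in $x$ and $\leq b$ in $y$. Let $\sigma>0$, and let $\xi,\eta$ be nonzero functions on $\FF_q$ such that
\begin{equation}\label{singular}
\sum_{x\in\FF_q}\psi(P(x,y))\,\xi(x)=\sigma\eta(y),\qquad
\sum_{y\in\FF_q}\psi(-P(x,y))\,\eta(y)=\sigma\xi(x).
\end{equation}
Then $\sigma$ is an eigenvalue of $\Gcal_n$ for $n=a+b+1$.
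\end{proposition}

\begin{proof}
First regard the coefficients of $P$ as indeterminates over $\ZZ$. The vector fields $E_1=\partial_x+(\partial_xP)\partial_z$ and $E_2=\partial_y$ satisfy, for $m\geq1$,
\[
(\ad E_1)^mE_2=-(\partial_x^m\partial_yP)\,\partial_z,\qquad
(\ad E_2)^mE_1=(\partial_x\partial_y^mP)\,\partial_z.
\]
They therefore satisfy the defining relations of $\mathfrak n$. Their flows at time $c$ are
\begin{equation}\label{flows}
(x,y,z)\mapsto(x+c,\ y,\ z+P(x+c,y)-P(x,y)),\qquad(x,y,z)\mapsto(x,\ y+c,\ z).
\end{equation}
These formulas have no denominators. Hence $\Acal$ acts on the span of $z$ and the monomials $x^iy^j$ with $i\leq a$, $j\leq b$. Give $x,y$ degree $1$ and $z$ degree $a+b$. Each $E_i$ lowers the degree, so $\Acal_m$ acts by zero on this span for $m\geq n$.

Now specialize the coefficients. It follows that $Q_n$ acts on $\FF_q^3$, with $U_1(\FF_q)$ and $U_2(\FF_q)$ acting by the flows \eqref{flows}. The functions
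\[
\phi_1(x,y,z)=\psi(z-P(x,y))\,\eta(y),\qquad\phi_2(x,y,z)=\psi(z)\,\xi(x)
\]
are invariant under $U_1(\FF_q)$ and $U_2(\FF_q)$ respectively. By \eqref{singular}, for $i\neq j$ the sum of the translates of $\phi_j$ under $U_i(\FF_q)$ is $\sigma\phi_i$. Choose $\mathbf x\in\FF_q^3$ with $\phi_2(\mathbf x)\neq0$. Then $gU_i(\FF_q)\mapsto\phi_i(g^{-1}\mathbf x)$ is a nonzero eigenfunction of $\Gcal_n$ with eigenvalue $\sigma$.
\end{proof}

\begin{theorem}\label{thm-sharp}
Let $n=a+b+1$.
\begin{enumerate}
\item One has $\lambda(\Gamma_n)\geq\sqrt{dq}$, where $d=\min(a,q-1)$.
\item Assume either that $b=1$ and $q>a$, or that $q=r^2$ and $\lcm(a,b)$ is a proper divisor of $r+1$. Then $\lambda(\Gamma_n)=\theta$, and $T$ has a finitely supported eigenfunction of eigenvalue $\theta$ on $\Gamma_n\backslash V$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g\in\FF_q[x]$ have degree $d$ and $d$ distinct roots in $\FF_q$. Take $P=g(x)y$. Let $\xi$ be $d^{-1/2}$ times the indicator function of the roots of $g$, and let $\eta=q^{-1/2}$. Then \eqref{singular} holds with $\sigma=\sqrt{dq}<q$. (This is the second eigenvalue of a Wenger graph, see \cite{CLL}.) Prop.~\ref{prop-poly} and Lemma \ref{lem-core} give (1), and also the first case of (2).

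In the second case, put $m=\lcm(a,b)$. The group of $m$-th powers in $\FF_q^\times$ strictly contains the group $\FF_r^\times$ of $(r+1)$-th powers. Choose an $m$-th power $\omega\notin\FF_r$, and choose $\psi$ trivial on $\FF_r$. The functions
\[
\chi_\pm=1_{\FF_r}-1_{\omega^{\pm1}\FF_r}
\]
are even and are supported on nonzero $m$-th powers. For the pairing $\psi(xy)$, the annihilator of a line $\nu\FF_r$ is $\nu^{-1}\FF_r$. Hence
\[
\sum_{x\in\FF_q}\chi_\pm(x)\psi(xy)=r\chi_\mp(y).
\]
Take $P=x^ay^b$, $\xi(x)=a^{-1/2}\chi_+(x^a)$ and $\eta(y)=b^{-1/2}\chi_-(y^b)$. A nonzero $m$-th power has exactly $a$ preimages under $x\mapsto x^a$ and $b$ preimages under $y\mapsto y^b$. Thus \eqref{singular} holds with $\sigma=r\sqrt{ab}=\theta$. Finally, $\sqrt{ab}\leq m\leq(r+1)/2<r$, so $\theta<q$. We conclude again by Prop.~\ref{prop-poly} and Lemma \ref{lem-core}.
\end{proof}

\section{Kac--Moody groups of arbitrary rank}

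We return to an arbitrary generalized Cartan matrix $A$, which need not be symmetrizable. We keep the notation $\rho$, $P_i$, $\Delta$ and $Q_n$ of the introduction.

\subsection{Angles between subspaces}
For orthogonal projections $P,P'$ in a Hilbert space, let $P\wedge P'$ be the projection onto the intersection of their images. Put
\[
\cos(P,P')=\|PP'-P\wedge P'\|.
\]
The normal form for a pair of projections (\cite{Hal}) shows that $\cos(1-P,1-P')=\cos(P,P')$. The next lemma is a standard form of the criterion of \cite{DJ}, \cite{EJ}, \cite{Kas}.

\begin{lemma}\label{lem-angle}
Let $(P_i)_{i\in I}$ be orthogonal projections such that $\cos(P_i,P_j)\leq\gamma\sqrt{a_{ij}a_{ji}}$ for $i\neq j$, where $\gamma\geq0$. Then the spectrum of $\sum_i(1-P_i)$ is contained in $\{0\}\cup[1-\gamma\rho,\infty)$.
\end{lemma}

\begin{proof}
Put $D=\sum_i(1-P_i)$. For a vector $f$, let $f_i=(1-P_i)f$. For $i\neq j$, the vectors $f_i$ and $f_j$ have the same image under $(1-P_i)\wedge(1-P_j)$. This common component contributes a nonnegative amount to their inner product. Hence
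\[
\operatorname{Re}\langle f_i,f_j\rangle\geq-\cos(P_i,P_j)\,\|f_i\|\,\|f_j\|.
\]
Summing over $i,j$ gives $\|Df\|^2\geq(1-\gamma\rho)\sum_i\|f_i\|^2$. In other words, $D^2\geq(1-\gamma\rho)D$. Since $D\geq0$, the result follows.
\end{proof}

\subsection{The spectral gap}

\begin{theorem}\label{thm-rank}
The following assertions hold.
\begin{enumerate}
\item For every congruence subgroup $\Gamma$, the nonzero spectrum of $\Delta$ on $L^2(\Gamma\backslash X)$ is bounded below by $1-\rho\sqrt q/(q+1)$.
\item For $n\geq2$, the nonzero Laplace eigenvalues of the Cayley graph of $Q_n$ with respect to $\bigcup_iU_i(\FF_q)\setminus\{1\}$ are at least $q-\rho\sqrt q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $J=\{i,j\}$ with $i\neq j$, and put $\theta_J=\sqrt{a_{ij}a_{ji}q}$. We use a superscript $J$ for the objects attached to the submatrix indexed by $J$. The natural map $\Lambda^J\to\Lambda$ is injective on $U^J$ and identifies $X^J$ with the $J$-residue of $o$. It maps $\Gamma_m^J$ into $\Gamma_m$, since $\Acal^J\to\Acal$ respects the grading.

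For (1), we may assume $\Gamma=\Gamma_n$. By Lemma \ref{lem-angle}, it suffices to prove
\begin{equation}\label{cosbound}
\cos(P_i,P_j)\leq\frac{\theta_J}{q+1}.
\end{equation}
If $a_{ij}=0$, the two projections commute and the left-hand side is zero. Assume $a_{ij}\neq0$. The space $L^2(\Gamma\backslash X)$ is the orthogonal sum of the spaces $L^2(\Gamma_E\backslash E)$, where $E$ runs through the $J$-residues modulo $\Gamma$ and $\Gamma_E$ is the stabilizer of $E$. Both projections preserve each summand.

Write $E=gX^J$ with $g\in\Lambda$, and choose $m$ such that $g\Gamma_mg^{-1}\subset\Gamma$. The subgroup $g\Gamma_m^Jg^{-1}$ of $\Gamma_E$ has finite covolume on $E$ (\S\ref{sec-rk2}), so it has finite index. Up to scaling the norm, $L^2(\Gamma_E\backslash E)$ is thus a subspace of $L^2(\Gamma_m^J\backslash X^J)$. On the latter space, $P_i\wedge P_j$ is the projection onto the constants. The images of $P_i$ and $P_j$ are the functions on vertices of types $i$ and $j$. The map between them induced by $P_i$ is $T/(q+1)$. Hence \eqref{cosbound} follows from Th.~\ref{thm-main}.

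For (2), let $\Pi_i$ be the average over $U_i(\FF_q)$ in the regular representation of $Q_n$. The Laplacian of the Cayley graph is $q\sum_i(1-\Pi_i)$. By Lemma \ref{lem-angle}, it suffices to prove $\cos(\Pi_i,\Pi_j)\leq\theta_J/q$. Again this is clear if $a_{ij}=0$. Otherwise, the subgroup generated by $U_i(\FF_q)$ and $U_j(\FF_q)$ is a quotient of $Q_n^J$, so it is enough to treat the regular representation of $Q_n^J$. There, $q\cos(\Pi_i,\Pi_j)$ is the largest absolute value of an eigenvalue of $\Gcal_n^J$ other than $\pm q$. This graph is bipartite, so Lemma \ref{lem-core} bounds this number by $\theta_J$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} A.~Ali, L.~Carbone and P.~Garrett, \emph{Eisenstein series on arithmetic quotients of rank 2 Kac--Moody groups over finite fields}, arXiv:2108.02919.

\bibitem{BL} B.~Bekka and A.~Lubotzky, \emph{Lattices with and lattices without spectral gap}, Groups Geom. Dyn. 5 (2011).

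\bibitem{CR} I.~Capdeboscq and B.~R\'emy, \emph{On some pro-$p$ groups from infinite-dimensional Lie theory}, Math. Z. 278 (2014).

\bibitem{CG} L.~Carbone and H.~Garland, \emph{Existence of lattices in Kac--Moody groups over finite fields}, Commun. Contemp. Math. 5 (2003).

\bibitem{CLL} S.~Cioab\u{a}, F.~Lazebnik and W.~Li, \emph{On the spectrum of Wenger graphs}, J. Combin. Theory Ser. B 107 (2014).

\bibitem{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{Dr} V.~Drinfeld, \emph{Proof of the Petersson conjecture for $GL(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988).

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

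\bibitem{Hal} P.~Halmos, \emph{Two subspaces}, Trans. Amer. Math. Soc. 144 (1969).

\bibitem{Har} R.~Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{Kash} M.~Kashiwara, \emph{The flag manifold of Kac--Moody Lie algebra}, in Algebraic analysis, geometry, and number theory, Johns Hopkins University Press, 1989.

\bibitem{Kas} M.~Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. 5 (2011).

\bibitem{Kos} J.-S.~Koskivirta, \emph{Automorphic forms on the stack of $G$-zips}, Results Math. 74 (2019).

\bibitem{Lu} G.~Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).

\bibitem{Ma} T.~Marquis, \emph{An introduction to Kac--Moody groups over fields}, European Mathematical Society, 2018.

\bibitem{Mo} M.~Morgenstern, \emph{Ramanujan diagrams}, SIAM J. Discrete Math. 7 (1994).

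\bibitem{Re} B.~R\'emy, \emph{Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris 329 (1999).

\bibitem{Ro} G.~Rousseau, \emph{Groupes de Kac--Moody d\'eploy\'es sur un corps local, II. Masures ordonn\'ees}, Bull. Soc. Math. France 144 (2016).

\bibitem{TX} Y.~Tian and L.~Xiao, \emph{Tate cycles on some quaternionic Shimura varieties mod $p$}, Duke Math. J. 168 (2019).

\bibitem{Ti} J.~Tits, \emph{Uniqueness and presentation of Kac--Moody groups over fields}, J. Algebra 105 (1987).

\bibitem{Us} \emph{A proof of Ustimenko's eigenvalue conjecture for the graphs $D(k,q)$ via Bruhat--Tits quotients}, preprint, arXiv:2612.41063.

\end{thebibliography}

\end{document}
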